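\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmVolume}{Theorem~\ref{thm:volume}}
\newtheorem*{thmFamily}{Theorem~\ref{thm:family}}
\newtheorem*{thmZero}{Theorem~\ref{thm:zero}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\nbhd}{\mathcal{N}}
\newcommand{\HF}{\widehat{\mathrm{HF}}}
\newcommand{\CF}{\widehat{\mathrm{CF}}}
\newcommand{\CFD}{\widehat{\mathrm{CFD}}}
\newcommand{\lk}{\ell k}
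\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\baselineskip 14pt

\title{L-space knots of bounded genus and volume, and multiple twist families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hedden and Watson conjectured, in an equivalent form, that each genus is realized by only finitely many L-space knots. This is known within any family obtained by twisting a knot along one unknot. We prove it for every collection of knots of bounded volume. In particular it holds for all knots obtained from a fixed knot by Dehn surgery on a fixed link, with any number of components and any linking numbers. The proof regards the bordered Floer invariant of a link exterior as a complex of sheaves on a product of nodal curves and studies its support. We also show that a twist family with linking number zero contains at most two L-space knots, and that these are consecutive, as Baker and Motegi expected.
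\end{abstract}

\maketitle

\section{Introduction}

A rational homology sphere $Y$ is an \emph{L-space} if $\HF(Y)$ has rank $|H_1(Y;\Z)|$, the least possible value. An \emph{L-space knot} is a knot in $S^3$ with a nontrivial L-space surgery, of either sign. Such a knot is fibered \cite{Gh,NiF}. Moreover it or its mirror is \emph{tight fibered}, meaning that its open book supports the tight contact structure \cite{He}.

Hedden and Watson \cite[Conjecture~6.7]{HW} proposed that only finitely many knots share the knot Floer homology of a given L-space knot. Baker and Motegi \cite{BM1} showed this to be equivalent to the following.

\begin{conjecture}\label{conj}
For each $g$, the set of L-space knots of genus $g$ is finite.
\end{conjecture}

They studied the conjecture in a \emph{twist family} $\{K_n\}$, where $K_n$ is the image of a knot $K$ under $(-\frac1n)$--surgery on an unknot $c$ that is neither split from $K$ nor a meridian of $K$. They proved it for such families when $|\lk(K,c)|\neq1$ in \cite{BM1}. The remaining case was settled in \cite[Theorem~1.9]{BM2}, using work of Baker and Taylor \cite{BT}.

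Beyond twist families, the conjecture holds for $g\le2$ \cite{Gh,FRW} and for closures of positive braids \cite{BM1}. The monodromy of a hyperbolic L-space knot has no fixed points \cite{NiFix,GS}. Aougab, Futer and Taylor \cite{AFT} estimate the translation length of a pseudo-Anosov map by its number of fixed points, provided that it sends no curve to a disjoint curve. See also \cite{MS} for particular infinite families of tight fibered knots, and \cite{BHS} for other finiteness theorems about fibered knots.

\subsection{Knots of bounded volume}

Let $\vol(K)$ be the total volume of the hyperbolic pieces in the torus decomposition of the exterior of $K$. Our main result applies to hyperbolic and satellite knots alike.

\begin{theorem}\label{thm:volume}
For any $g$ and $V$, there are only finitely many L-space knots $K$ with $g(K)\le g$ and $\vol(K)\le V$.
\end{theorem}

Dehn filling does not increase simplicial volume \cite[Section~6.5]{Th}. So we obtain:

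\begin{corollary}\label{cor:link}
Let $K\cup L$ be a link in $S^3$. Among the images of $K$ under all Dehn surgeries on $L$ that yield $S^3$, there are only finitely many L-space knots of each genus.
\end{corollary}

The case where $L$ is one unknot is the finiteness theorem of \cite{BM1,BM2}. The corollary also covers twisting along several circles, annulus twists, and their combinations. In these families, twists of opposite signs can cancel in the genus and in the Alexander polynomial, so the methods for one circle do not apply.

We do not prove Conjecture~\ref{conj} itself. By Theorem~\ref{thm:volume}, it is equivalent to the statement that the genus of an L-space knot bounds its volume.

Work of Brock reduces Theorem~\ref{thm:volume} to the following statement about monodromies. Here $T_c$ denotes the Dehn twist along $c$.

\begin{theorem}\label{thm:family}
Let $S$ be a compact oriented surface with connected boundary, $f$ a mapping class of $S$, and $c_1,\dots,c_m$ simple closed curves in $S$. Only finitely many L-space knots occur as bindings of the open books
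\[ (S,\ f\,T_{c_1}^{n_1}\cdots T_{c_m}^{n_m}),\qquad (n_1,\dots,n_m)\in\Z^m. \]
\end{theorem}

The curves may intersect or repeat. The L-space hypothesis cannot be weakened to a bound on the rank of knot Floer homology, since a twist family may contain infinitely many fibered knots with the same knot Floer homology \cite{HW}.

\subsection{Twist families with linking number zero}

When $\lk(K,c)=0$, Baker and Motegi \cite[Theorem~1.5]{BM1} showed that $\{K_n\}$ contains at most three L-space knots, with indices differing by at most $2$. They expected the bounds two and $1$. We confirm this.

\begin{theorem}\label{thm:zero}
Let $\{K_n\}$ be a twist family with $\lk(K,c)=0$. If each of $K_m$ and $K_n$ is tight fibered up to mirroring, then $|m-n|\le1$. In particular, $K_n$ is an L-space knot for at most two integers $n$.
\end{theorem}

This is sharp: the family given by the Whitehead link contains the unknot and a trefoil.

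\subsection{Notation and organization}

We write $\nbhd(*)$ for an open tubular neighborhood, $M_K$ for the exterior of $K$, and $x(\cdot)$ for the Thurston norm. Throughout, $G$ is the exterior of a trefoil and $F_0$ is its fiber. A curve in a surface is \emph{essential} if it bounds no disk. Two curves \emph{meet} if their geometric intersection number is positive. A curve $c$ on a surface in a $3$--manifold has a meridian $\mu_c$ and a surface framing $\lambda_c$. Thus $(\mu_c+n\lambda_c)$--surgery inserts $n$ Dehn twists along $c$. The core of the $\lambda_c$--surgery is $c^*$.

In Section~\ref{sec:sheaves} we express the Floer homology of Dehn fillings as sheaf cohomology. This rests on mirror symmetry for the punctured torus, whose relation to Dehn surgery is due to Lekili and Perutz \cite{LPe}. Section~\ref{sec:pairs} proves a rigidity property of pairs of curves in the exterior of an L-space knot. It can be viewed as a two-component relative of Property G for knots in L-spaces; see \cite{NiS}. Section~\ref{sec:growth} gives an algebraic criterion for the growth of cohomology. Section~\ref{sec:level} verifies the criterion, using a circular version of the weak reductions of Scharlemann and Thompson \cite{ST1}. Theorems~\ref{thm:family} and \ref{thm:volume} are proved in Section~\ref{sec:proof}. Theorem~\ref{thm:zero} is proved in Section~\ref{sec:zero}, independently of the rest. We end with some questions.

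\section{Dehn fillings and sheaves on nodal curves}\label{sec:sheaves}

We work over the algebraic closure $\F$ of $\Z/2\Z$.

\subsection{Twisted coefficients}

Let $Y$ be a closed oriented $3$--manifold. A character $\omega$ of $H_2(Y)$, with values in an extension field of $\F$, defines a twisted group $\HF(Y;\omega)$. For instance, a $1$--cycle $\eta$ and a nonzero scalar $t$ give the character $h\mapsto t^{\eta\cdot h}$; we then say that the coefficients are \emph{twisted by $\eta$}. For $h\in H_2(Y)$, let $\HF(Y,h,j;\omega)$ be the summand on which $\langle c_1(\mathfrak s),h\rangle=j$.

\begin{lemma}\label{lem:twisted}\
\begin{enumerate}
\item If $|j|>x(h)$, then $\HF(Y,h,j;\omega)=0$.
\item If $\omega$ is nontrivial on an embedded sphere, then $\HF(Y;\omega)=0$.
\item If $Y$ has no nonseparating sphere, then $\HF(Y,h,\pm x(h);\omega)\neq0$ for every $\omega$.
\end{enumerate}
\end{lemma}

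\begin{proof}
Part (1) is the adjunction inequality \cite{OS1}. Part (2) is the K\"unneth formula: an $S^1\times S^2$ summand contributes the mapping cone of $1-\omega([S^2])$ as a tensor factor.

For (3), the K\"unneth formula allows us to assume that $Y$ is irreducible, and the case $b_1(Y)=0$ is clear. Otherwise Ni \cite[Theorem~3.6]{NiS} proves nonvanishing with Novikov coefficients twisted by any class in a nonempty open subset of $H_1(Y;\mathbb R)$. Hence the universally twisted complex, which is finite and free over the group ring, has nonzero homology over the field of fractions. By semicontinuity so does each specialization.
\end{proof}

\subsection{The sheaf of a manifold with torus boundary components}

Let $E$ be the nodal curve obtained from $\PP^1$ by identifying $0$ and $\infty$. Denote its node by $o$ and its normalization by $\nu\colon\PP^1\to E$. Then $E-\{o\}=\Gm$, with coordinate $t$. Let $\OO(n)$ be the line bundle of $n$ times the point $t=1$. On a power of $E$ we use the same notation with $n$ a vector.

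A \emph{periodic complex} $\B$ is a coherent sheaf with an endomorphism of square zero, regarded as a complex with that sheaf in every degree. It has one cohomology sheaf, whose support we call the support of $\B$, and one hypercohomology group $H(\B)$. We write $\B(n)=\B\otimes\OO(n)$. Pushforwards and tensor products are derived.

Consider a torus with basis $(\mu,\lambda)$, and let $\A$ be its algebra in bordered Floer homology \cite{LOT}. Bounded type D structures over $\A$ are ungraded twisted complexes in the Fukaya category of the punctured torus with one stop. Solid tori correspond to simple closed curves, and gluing corresponds to taking morphisms \cite{Au,HRW}. Adding a second stop embeds this category in one generated by three arcs, with endomorphism algebra
\[ P_0\ \overset{x,\,y}{\rightrightarrows}\ P_1\ \overset{a,\,b}{\rightrightarrows}\ P_2,\qquad a\circ x=b\circ y=0. \]
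We take $P_2$ parallel to $\lambda$. Define a functor $\Phi$ by
\[ \Phi P_0=\nu_*\OO_{\PP^1}(-1),\qquad \Phi P_1=\nu_*\OO_{\PP^1},\qquad \Phi P_2=\OO_o. \]
It sends $x,y$ to the sections vanishing at $0,\infty$, and $a,b$ to evaluation at $0,\infty$. So it carries type D structures to periodic complexes on $E$.

We use mirror symmetry \cite{BD,LPe,LP} in the following form.
\begin{quote}
If $X$ is a closed curve with zero rotation number, then $\Phi X$ is a perfect complex, and $\Phi$ induces an isomorphism $\Hom^*(X,D)\cong\Hom^*(\Phi X,\Phi D)$ for every twisted complex $D$.
\end{quote}
The curve $\lambda$ with holonomy $t$ is the cone of $x-ty$, and goes to the skyscraper $\OO_t$. The curve $\mu$ is the cone of $a+b$, and goes to $\OO$. For these two curves the isomorphism can be checked directly on $D=P_0,P_1,P_2$, and they split-generate the other closed curves. The Dehn twist along $\lambda$ becomes tensoring with $\OO(\pm1)$.

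Now let $W$ be a compact connected oriented $3$--manifold whose boundary consists of $m$ tori with bases $(\mu_i,\lambda_i)$. After joining the tori by a tree of arcs, we have a bounded type D structure $\CFD(W)$ over $m$ copies of $\A$ \cite{Za,Ha}. Applying $\Phi$ in each variable gives a periodic complex $\B(W)$ on $E^m$. The pairing theorem and its twisted version \cite{LOT} then read as follows, with a suitable convention for the sign of $n$.
\begin{itemize}
\item[(B1)] Filling the $i$th torus along $\mu_i+n\lambda_i$ corresponds to tensoring with $\OO(n)$ in the $i$th variable and pushing forward along that variable.
\item[(B2)] Restricting the $i$th variable to $\Gm$ corresponds to filling along $\lambda_i$, with coefficients $\F[t_i^{\pm1}]$ twisted by the core.
\end{itemize}
We may also leave one boundary torus untouched by $\Phi$. Then $\B(W)$ is a complex of sheaves of $\A$--modules, and (B1) and (B2) respect the action.

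\subsection{L-space knots}

If $K$ is fibered and $c$ is a curve on a page, let $M_K(c)$ be the result of $\lambda_c$--surgery on $c$ in $M_K$.

\begin{lemma}\label{lem:Lspace}
Let $K$ be a nontrivial L-space knot and $c$ an essential curve on a page.
\begin{enumerate}
\item Neither $M_K(c)$ nor $M_K(c)\cup G$ has a nonseparating sphere.
\item $\CFD(M_K)$ is indecomposable. For each genus it has only finitely many possible homotopy types.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A nonseparating sphere in $M_K(c)$ gives one in the $\lambda_c$--surgery on $c\subset S^3$. Then $c$ is an unknot and $\lambda_c$ is its Seifert framing \cite{Ga3}. A fiber containing such a curve supports an overtwisted contact structure, and so does its mirror; see \cite[Lemma~3.3]{BM1} and \cite{Y}. This is impossible.

So $M_K(c)$ is a connected sum of irreducible manifolds. Gluing $G$ to the summand with boundary gives an irreducible manifold or a surgery on the trefoil. Neither has a nonseparating sphere.

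(2) Up to mirroring, the knot Floer complex of $K$ is a staircase determined by the Alexander polynomial, whose coefficients lie in $\{0,\pm1\}$ \cite{OS2}. It determines $\CFD(M_K)$ \cite{LOT}, which is a single closed curve with trivial local system \cite{HRW}. This curve is homologous to the longitude and so is primitive. Hence it is an indecomposable object \cite{HKK,HRW}.
\end{proof}

\section{Pairs of curves in the exterior of an L-space knot}\label{sec:pairs}

Let $K$ be a nontrivial L-space knot and $c$ an essential curve on a page. Twist the differential module $\A\boxtimes\CFD(M_K(c))$ by $c^*$, and let $s(c)$ be the dimension of its homology over $\F(t)$. Pairing with $G$ and using Lemmas~\ref{lem:twisted}(3) and \ref{lem:Lspace}(1), we see that $s(c)>0$.

\begin{proposition}\label{prop:pair}
Let $c$ and $e$ be essential curves on distinct pages of $K$, and put $W=M_K-\nbhd(c\cup e)$. Suppose that $\lambda_e$ bounds a disk $D$ in $M_K(c)-\nbhd(e)$ with $d=c^*\cdot D\neq0$. If $s(e)\le s(c)$, then $\lambda_c$ and $\lambda_e$ cobound an annulus in $W$.
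\end{proposition}

\begin{proof}
The planar surface $P=D\cap W$ has one boundary curve on the torus of $e$, so it is nonseparating. We may therefore join that torus to $\partial M_K$ by an arc disjoint from $P$. Join the torus of $c$ to $\partial M_K$ by any arc. Let $\B$ be the resulting complex of sheaves of $\A$--modules on $E\times E$, with coordinates $(t_c,t_e)$.

\begin{claim}\label{claim:support}
We have $|d|=1$. With suitable orientations, the support of $\B$ consists of the closure $\Delta$ of $\{t_ct_e=1\}$ and at most one further point.
\end{claim}

\begin{proof}
Fill along $\lambda_c$. By the choice of arc, the resulting bordered manifold is the boundary connected sum of $M_K(c)$ and a solid torus with meridian $\lambda_e$. The cycle $c^*$ winds $d$ times around this solid torus. By (B2), the support of $\B$ in $\Gm\times E$ is thus the curve $t_c^dt_e=1$, and the cohomology sheaf has generic length $s(c)$ along it.

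This curve has degree $|d|$ over the second factor. Pushing forward to that factor gives
\[ s(e)=|d|\,s(c)+\ell, \]
where $\ell$ is the generic length of the cohomology sheaf along $\{o\}\times E$. Hence $|d|=1$ and $\ell=0$. So the support is the union of $\Delta$ and a finite set.

By (B1), the derived global sections of $\B$ form the module $\A\boxtimes\CFD(M_K)$. This module splits according to the connected components of the support, and each isolated point contributes a nonzero summand. By Lemma~\ref{lem:Lspace}(2) there is at most one such point.
\end{proof}

Orient the curves so that $\partial[P]=\lambda_c+\lambda_e$. The class $[P]$ gives $\CFD(W)$ an Alexander grading. We normalize it as usual: when $P$ is capped off to a closed surface $\widehat P$ by gluing, the gradings of the pieces add up to $\frac12\langle c_1,[\widehat P]\rangle$.

On each of the two tori, this grading records height in the infinite cyclic cover to which $\lambda$ lifts as a closed curve. The punctures lie at half-integer heights. The arrows $x,y$ preserve height, while $a,b$ change it by $\mp\frac12$. So $\Phi$ lifts to the infinite chain $\widetilde E=\bigcup_{A\in\Z}E_A$ of projective lines covering $E$, whose nodes are at half-integer heights.

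For $W$ only the sum of the two heights is defined. Thus $\B$ is the pushforward of a complex $\widetilde\B$ on the infinite cyclic cover
\[ Q=(\widetilde E\times\widetilde E)/\Z\longrightarrow E\times E, \]
where $\Z$ shifts the two heights in opposite directions. Let $Q_A\subset Q$ be the image of $E_A\times E_0$, and let $\Delta_A$ be the closure of $\{t_ct_e=1\}$ in $Q_A$. The four corners of $Q_A$ have total heights $A-1,A,A,A+1$, and $\Delta_A$ passes through the middle two. Therefore
\begin{equation}\label{eq:disjoint}
Q_A,\ Q_{-A}\ \text{and}\ \Delta_0\ \text{are pairwise disjoint when } A\ge2.
\end{equation}
If we fill along both $\lambda_c$ and $\lambda_e$, then $\widehat P$ is a sphere, so only the grading $0$ occurs. Hence the one-dimensional part of the support of $\widetilde\B$ is $\Delta_0$. The splitting argument in Claim~\ref{claim:support} applies equally on $Q$. So the support of $\widetilde\B$ has at most one point outside $\Delta_0$.

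Now glue a copy of $G$ to each boundary torus of $W$, matching $\partial F_0$ with $\lambda_c$ and with $\lambda_e$. Call the result $Y$. Since $c$ and $e$ are homotopically nontrivial in $M_K$, the manifold $W$ is irreducible with incompressible boundary. Hence $Y$ is irreducible and $x([\widehat P])=x([P])+2$. By Lemma~\ref{lem:twisted}(3), $\HF(Y)$ is nonzero in the gradings $\pm A$, where
\[ A=\tfrac12x([P])+1. \]

The curve of the trefoil has zero rotation number and lies strictly between heights $-1$ and $1$ \cite{HRW}. It misses the lifts of $\lambda$ at nonzero integer heights, and the lifts of $P_2$ at heights other than $\pm\frac12$. Its complex on $\widetilde E$ is therefore supported on $E_0$. So the part of $\HF(Y)$ in grading $\pm A$ is the hypercohomology of $\widetilde\B$ tensored with a perfect complex supported on $Q_{\pm A}$. It follows that the support of $\widetilde\B$ meets both $Q_A$ and $Q_{-A}$. By \eqref{eq:disjoint} we must have $A<2$.

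Since $x([P])$ is even, it is zero. Take a norm-minimizing representative of $[P]$ with coherently oriented boundary. It has just two boundary curves, so it contains the desired annulus.
\end{proof}

\section{Growth of cohomology under twisting}\label{sec:growth}

This section is purely algebraic. The functors that we use have bounded amplitude. So when estimating ranks we may replace a periodic complex by a long truncation, and work in the bounded derived category of coherent sheaves. There, for an effective Cartier divisor $D$ on a scheme $V$,
\begin{equation}\label{eq:local}
\Hom_{V-D}(\C,\C')=\varinjlim_b\ \Hom_V(\C,\C'(bD)).
\end{equation}

Fix an effective Cartier divisor $Z$ on $E$ with support $o$. Let $\B$ be a periodic complex on $E\times E^m$, with coordinates $t,t_1,\dots,t_m$, and put $U=\Gm\times E^m$. For $n=(n_0,\dots,n_m)$ and $a\ge0$, let $r_a(\B,n)$ be the rank of the natural map
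\[ H(\B(n)(-aZ))\longrightarrow H(\B(n)(aZ)), \]
where $Z$ is pulled back from the first factor. Clearly $r_a(\B,n)\le\dim H(\B(n))$.

Call a sequence of vectors $n$ \emph{divergent} if every coordinate tends to infinity in absolute value. We say that $\B$ \emph{grows} along the sequence if $r_a(\B,n)$ is unbounded for each $a$.

\begin{lemma}\label{lem:invariance}
Suppose that $\B$ and $\B'$ are isomorphic over $U$. If $\B'$ grows along a sequence, then so does $\B$.
\end{lemma}

\begin{proof}
By \eqref{eq:local}, for some $b$ the natural map $\B'(-bZ)\to\B'(bZ)$ factors through $\B$. Hence $r_{a+b}(\B',n)\le r_a(\B,n)$.
\end{proof}

Let $C_1,\dots,C_p$ be disjoint nonempty subsets of $\{1,\dots,m\}$ with union $J$; we allow $p=0$. Choose integers $w_e$ for $e\in J$ that are distinct within each $C_j$. Define a subtorus $T\subset\Gm\times\Gm^J$, with coordinates $(t,s_1,\dots,s_p)$, by
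\begin{equation}\label{eq:torus}
t_e=s_j\,t^{w_e}\qquad(e\in C_j).
\end{equation}
Choose a smooth projective toric compactification $\overline T$ on which $t$ and all the $t_e$ extend to maps to $\PP^1$. Let $\iota\colon\overline T\to E\times E^J$ be the induced map, and put $L_n=\iota^*\OO(n)$.

\begin{lemma}\label{lem:toric}
Let $\phi\colon L\to L'$ be a nonzero map of line bundles on $\overline T$. Along any divergent sequence, the rank of $H^*(L\otimes L_n)\to H^*(L'\otimes L_n)$ is unbounded.
\end{lemma}

\begin{proof}
The characters $t$ and $t_e$, for $e\in C_j$, are the vectors $u_0=(1,0)$ and $u_e=(w_e,\varepsilon_j)$ in $\Z\oplus\Z^p$. Linearize $\OO_{\PP^1}(k)$ so that its cohomology has weights between $0$ and $k$, and linearize $L$ and $L'$ arbitrarily.

An equivariant line bundle assigns to each ray $\rho$ of the fan an affine hyperplane normal to $\rho$, which we call its \emph{wall}. The weight $v$ part of the cohomology is computed by a complex that depends only on which side of each wall contains $v$ \cite[Section~3.5]{Fu}. Let $\chi(v)$ be the Euler characteristic of the weight $v$ part of $H^*(L_n)$.

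It suffices to find, along a subsequence, weights $v$ with $\chi(v)\neq0$ whose distance from every wall tends to infinity. Indeed, tensoring with $L$ or $L'$ moves the walls a bounded distance. So on a large ball around $v$, all weight spaces are identified with one nonzero group, and each monomial of $\phi$ acts by an isomorphism. Taking the leading monomial of $\phi$ shows that $\phi$ is injective on the sum of the weight spaces in a slightly smaller ball.

Choose $e_j\in C_j$ for each $j$, and put $\rho=(1,-w_{e_1},\dots,-w_{e_p})$. The fan refines the arrangement of hyperplanes $u_e^\perp$, so $\rho$ and $-\rho$ are rays of it. On the divisor of either ray, $(t_{e_1},\dots,t_{e_p})$ is a birational morphism to $(\PP^1)^p$. The other coordinates are constant there, because the $w_e$ are distinct within each $C_j$.

The jump of $\chi$ across a wall is, up to sign, the weighted Euler characteristic of $L_n$ restricted to the corresponding divisor. By the K\"unneth formula, the jump across the wall of $\pm\rho$ has absolute value $1$ on a box $B^\pm$ with edge vectors $n_{e_j}u_{e_j}$, and is zero outside it. The two boxes differ by the translation
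\[ \delta=n_0u_0+\sum_{j=1}^p\ \sum_{e\in C_j-\{e_j\}}\sgn(w_e-w_{e_j})\,n_eu_e. \]

The $e_j$ can be chosen so that $\delta$ is unbounded. If each $C_j$ has one element, then $\delta=n_0u_0$. Otherwise take $e,e'$ in some $C_j$ with consecutive values of $w$. The vectors $\delta$ for the choices $e_j=e$ and $e_j=e'$ differ by $\pm(n_eu_e+n_{e'}u_{e'})$. This is unbounded, as $u_e$ and $u_{e'}$ are linearly independent.

Pass to a subsequence on which $|\delta|\to\infty$. All edges of $B^+$ become long, and the number of walls is fixed. So $B^+$ contains a point whose distance from $B^-$, and from all walls other than those of $\pm\rho$, tends to infinity. Take a segment through this point in the direction $u_0$, long but short compared with that distance, whose ends are far from the walls of $\pm\rho$. The values of $\chi$ at the two ends differ by $1$. One of the ends is the required weight.
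\end{proof}

\begin{proposition}\label{prop:growth}
Let $\pi\colon E\times E^m\to E\times E^J$ be the projection and $\xi$ the generic point of $T$. Suppose that $\B|_U$ has a direct summand $\B'$ with the following properties.
\begin{enumerate}
\item[(a)] Every point of the support of $\B'$ above $\xi$ has $t_z=o$ for all $z\notin J$.
\item[(b)] The stalk $(\pi_*\B')_\xi$ is quasi-isomorphic to a nonzero vector space over the residue field $\F(T)$, with zero differential.
\end{enumerate}
Then $\B$ grows along every divergent sequence.
\end{proposition}

\begin{proof}
We may assume that each coordinate of $n$ has constant sign. Fix a large integer $N$. For $z\notin J$ and $|n_z|$ large, there are morphisms on the $z$th factor
\[ \OO\to\OO(n_z)\to\OO_{NZ}\quad(n_z>0),\qquad \OO_{NZ}[-1]\to\OO(n_z)\to\OO\quad(n_z<0), \]
whose composites are the restriction map and its dual. For the first, lift a trivialization of $\OO(n_z)$ on $NZ$ to a global section. The second is obtained by duality.

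Tensor these with $\B$ and apply $\pi_*$. We get a morphism $u\colon\C\to\C'$ on $E\times E^J$ that is independent of $n$. For all late terms of the sequence, it factors through the pushforward of $\B\otimes\bigotimes_{z\notin J}\OO(n_z)$. It also factors as $\C\to\pi_*\B\to\C'$.

By (a) and (b), after localizing at $\xi$ the complex $\B'$ is supported at one closed point. For $N$ large, a local equation of $NZ$ in any variable $z\notin J$ then acts on it as zero in the derived category. So on the summands coming from $\B'$, the map $\C_\xi\to(\pi_*\B)_\xi$ is a split epimorphism and $(\pi_*\B)_\xi\to\C'_\xi$ is a split monomorphism. By (b), the identity of $\F(T)$ factors through $u_\xi$.

Fix $a$. Spread this factorization over a neighborhood of $\xi$ and apply \eqref{eq:local}. We obtain an effective Cartier divisor $D$ not containing $T$, and morphisms
\[ \iota_*\iota^*\OO(-D)\longrightarrow\C(-aZ)\overset{u}{\longrightarrow}\C'(aZ)\longrightarrow\iota_*\iota^*\OO(D) \]
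whose composite is the natural map. Tensor with the remaining factors of $\OO(n)$ and take hypercohomology. The middle map then factors through the map defining $r_a(\B,n)$. The composite has unbounded rank by Lemma~\ref{lem:toric}.
\end{proof}

\section{Surgeries on level curves}\label{sec:level}

For a curve $x$ in a closed surface $\Sigma$, let $\Sigma_x$ be the result of compressing $\Sigma$ along $x$. Let $N(x,y)$ be $\Sigma\times[0,1]$ with $2$--handles attached along $x\times\{0\}$ and $y\times\{1\}$. Its boundary is $\Sigma_x\sqcup\Sigma_y$.

A \emph{presentation} of a closed connected $3$--manifold $X$ with a link consists of:
\begin{itemize}
\item a closed oriented surface $\Sigma$ without sphere components, containing a copy of the punctured torus $F_0$ in a component that we call \emph{main};
\item essential curves $\alpha,\beta$ in the main component, disjoint from $F_0$;
\item a homeomorphism $\theta\colon\Sigma_\beta\to\Sigma_\alpha$ that restricts to the trefoil monodromy on $F_0$, with $X=N(\alpha,\beta)/\theta$;
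\item \emph{level curves} $e_1,\dots,e_m$, disjoint from $F_0$, at distinct heights in $\Sigma\times(0,1)$.
\end{itemize}
Thus $G\subset X$. Let $X^\circ$ be the exterior of the level curves, $X(n)$ its filling along the slopes $\mu_{e_i}+n_i\lambda_{e_i}$, and $h=[\Sigma_\alpha]$. We give $\alpha$ height $0$ and $\beta$ height $1$, and put all curves in minimal position.

A \emph{chain} is a sequence of these curves, of increasing height, in which consecutive terms meet. Two curves are \emph{linked} if they are the ends of a chain.

\subsection{Simplifying a presentation}

\begin{lemma}\label{lem:slab}
Suppose that $x$ and $y$ are curves in the main component, disjoint from $F_0$, that meet. Then $\Sigma_x$ and $\Sigma_y$ are incompressible and norm-minimizing in $N(x,y)$. Moreover $N(x,y)$ is irreducible, apart from a possible lens space summand.
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ is connected. In the compression body of $x$, an essential disk is bounded by $x$ or by the boundary of a punctured torus containing $x$. The same holds for $y$. If two such disks on opposite sides are disjoint, then $x$ and $y$ lie in one punctured torus. In that case $N(x,y)$ is the connected sum of a product with a lens space or $S^3$. Otherwise the splitting is strongly irreducible, and $N(x,y)$ is irreducible with incompressible boundary \cite{CG}.

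For the norm, put $\Sigma'=\Sigma-\operatorname{int}F_0$. Choose nonseparating curves $a,b\subset\Sigma'$ such that $a$ meets $x$ and $b$ meets $y$. Attach $2$--handles to $\Sigma'\times[0,1]$ along $a\times\{0\}$ and $b\times\{1\}$ to obtain a balanced sutured manifold, and place $x$ below $y$ inside it. After twisting $k$ times along $x$ and $l$ times along $y$, with $k$ and $l$ large, its sutured Floer homology has rank $i(a,T_x^kT_y^lb)$. This grows like a positive multiple of $kl$ \cite[Proposition~3.4]{FM}.

Let $N'$ be the result of surgery along both $\lambda_x$ and $\lambda_y$. If its sutured Floer homology vanished, the surgery triangles would bound the above rank by a linear function of $k$ and $l$. So it does not vanish, and $R_\pm(N')$ are norm-minimizing \cite{Ju}. The horizontal surfaces $\Sigma'_x,\Sigma'_y\subset N'$ have the same homology class and Euler characteristic as $R_\pm(N')$, so they are norm-minimizing too. The region between them is $N(x,y)$ with $F_0\times[0,1]$ removed. Gluing this product back along an annulus preserves the conclusion \cite[Lemma~3.12]{Ga1}.
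\end{proof}

Viewed from the bottom, $N(\alpha,\beta)$ is built from $\Sigma_\alpha$ by a $1$--handle with belt circle $\alpha$, followed by a $2$--handle along $\beta$. Suppose that $\alpha$ and $\beta$ are not linked. A level curve linked to $\alpha$ then misses $\beta$, and it misses every higher level curve that is not linked to $\alpha$. So we can move the level curves linked to $\alpha$ above the $2$--handle, and the others below the $1$--handle. The two handles can then be interchanged. This produces a level surface $\Sigma_{\alpha,\beta}$, compressed along both curves, that is disjoint from the link and represents $h$.

We call this operation \emph{sorting}. Surgery along $\lambda_z$ on a level curve $z$ inserts a $2$--handle along $z$ followed by a $1$--handle. Hence sorting applies in the same way between any two consecutive surgered curves that are not linked.

\begin{lemma}\label{lem:thin}
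Without changing $X^\circ$, $G$, $h$ or the framings, we may choose the presentation so that $\alpha$ and $\beta$ are linked or parallel.
\end{lemma}

\begin{proof}
Suppose that they are neither. Sort, and cut $X$ along $\Sigma_{\alpha,\beta}$ instead of $\Sigma_\alpha$. The new data are the surface $\Sigma_\beta$ and the curves $\alpha$ and $\theta^{-1}(\beta)$. We must check that these curves are essential in the main component.

Since $\theta$ preserves main components, there are two cases. If $\alpha$ and $\beta$ are both nonseparating, then $\alpha$ could bound a disk in $\Sigma_\beta$ only if it were parallel to $\beta$. Otherwise both cut off subsurfaces of the same genus away from $F_0$. These cannot be nested, as the curves are not parallel. So they are disjoint, and $\alpha$ remains essential in the main component. The same applies to $\beta$.

Each such step raises $\chi(\Sigma)$ by $2$, so the process ends.
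\end{proof}

\subsection{Growth}

Let $\eta\in H_1(X^\circ)$. Represent it by a knot, and let $\B_\eta$ be the periodic complex on $E\times E^m$ of the exterior of this knot in $X^\circ$. The first variable belongs to the knot. There we take $\lambda$ to be the meridian of the knot, and $\mu$ to be any longitude. By (B2), the restriction $\B_\eta|_U$ is the invariant of $X^\circ$ twisted by $\eta$. So by Lemma~\ref{lem:invariance}, whether $\B_\eta$ grows does not depend on the choice of knot or longitude.

\begin{proposition}\label{prop:level}
Suppose that every term $n$ of a divergent sequence satisfies the following.
\begin{enumerate}
\item[(i)] $X(n)$ has no nonseparating sphere.
\item[(ii)] Every class in $H_2(X(n))$ that has zero intersection with $\eta$ is a multiple of $h$.
\item[(iii)] For each level curve $e$, every disk bounded by $\lambda_e$ in $X(n)-\nbhd(e)$ and disjoint from $G$ has zero intersection with $\eta$.
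\end{enumerate}
Then $\B_\eta$ grows along the sequence.
\end{proposition}

\begin{proof}
We use induction on $m$. All disks and annuli below are disjoint from $G$.

\smallskip\noindent\emph{Step 1: Removing curves.}
Suppose that some $\lambda_e$ bounds a disk in $X^\circ$. By (iii), we may choose the knot representing $\eta$ to miss it. Twisting along the disk shows that the filled knot exterior is unchanged if we replace $n_e$ by $0$.

Similarly, suppose that $\lambda_e$ and $\lambda_{e'}$, with $e\neq e'$, cobound an annulus in $X^\circ$ that has zero intersection with $\eta$. Choose the knot to miss it. Twisting along the annulus replaces $(n_e,n_{e'})$ by $(n_e+n_{e'},0)$. After passing to a subsequence, $n_e+n_{e'}$ is either constant or divergent.

By (B1), these changes do not affect the numbers $r_a$. They preserve (i)--(iii), since the homeomorphisms fix the knot and carry filling cores to filling cores. A curve with constant coefficient can be filled and absorbed into the presentation, which lowers $m$. So we may assume that there are no such disks or annuli.

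Apply Lemma~\ref{lem:thin}. As there are no disks, every level curve is essential in $\Sigma$. Sorting also gives the following.
\begin{itemize}
\item[($*$)] A level curve that is not linked to $\alpha$ is not parallel to $\alpha$, and does not bound a punctured torus in which $\alpha$ is nonseparating. The same holds for $\beta$.
\end{itemize}

We note one more fact.
\begin{itemize}
\item[($**$)] Every component $R$ of $\Sigma_\alpha$ other than the main one has $\eta\cdot R\neq0$.
\end{itemize}
Indeed, each component of $N(\alpha,\beta)$ has as many top boundary components as bottom ones. So $R$ is nonseparating and $[R]\ne0$. A loop in $G$ meets $\Sigma_\alpha$ once and misses $R$, so $[R]$ is not a multiple of $h$. Now use (ii).

\smallskip\noindent\emph{Step 2: Choosing the torus $T$.}
If $\alpha$ and $\beta$ are linked, choose a chain
\[ \alpha=x_0,\ x_1,\ \dots,\ x_p,\ x_{p+1}=\beta \]
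with as many separating level curves as possible, and among these one of greatest length. If they are not linked, put $p=0$.

For $1\le j\le p$, let $C_j$ be the set of level curves that are parallel to $x_j$ and lie between $x_{j-1}$ and $x_{j+1}$. Any of them can replace $x_j$ in the chain. Put $J=\bigcup C_j$. By maximality:
\begin{itemize}
\item all of $C_j$ lies below all of $C_{j+1}$;
\item no level curve between two members of $C_j$ meets them;
\item no level curve $z\notin J$ is linked to both of its neighbors, in order of height, in $J\cup\{\alpha,\beta\}$.
\end{itemize}
In each case, a failure would give a longer chain with no fewer separating curves, or would link $\alpha$ to $\beta$.

Any two members of $C_j$ cobound a vertical annulus in $X^\circ$. By Step 1, it has nonzero intersection with $\eta$. So there are distinct integers $w_e$, for $e\in C_j$, whose differences are these intersection numbers.

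Let $X_J$ be obtained from $X$ by $\lambda_e$--surgery on every $e\in J$. The annuli between consecutive members $e,e'$ of each $C_j$ cap off to spheres in $X_J$. Twist coefficients by $\eta$ and the cores $e^*$, with variables $t$ and $t_e$. With suitable orientations, the character takes the value $t_e\,t_{e'}^{-1}\,t^{w_{e'}-w_e}$ on such a sphere. Reversing a core only inverts a variable, which preserves $\OO(n)$. The character is trivial on all these spheres exactly on the torus $T$ of \eqref{eq:torus}.

Let $\B'$ be the summand of $\B_\eta|_U$ on which $\langle c_1,h\rangle=\chi(\Sigma_\alpha)$. We verify the hypotheses of Proposition~\ref{prop:growth}.

\smallskip\noindent\emph{Step 3: Hypothesis \textup{(b)}.}
The spheres of Step 2 split $X_J$ as the connected sum of $|J|-p$ copies of $S^1\times S^2$ and a manifold $X'$. The manifold $X'$ is the cyclic union of the $N(x_j,x_{j+1})$. It has no nonseparating sphere, and in it $x(h)=-\chi(\Sigma_\alpha)$.

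If $\alpha$ and $\beta$ are linked, these two facts follow from Lemma~\ref{lem:slab}. If not, then $\alpha$ and $\beta$ are parallel, and sorting gives a sphere in $X^\circ$. By (i), $\alpha$ is separating. Then $X'$ is the connected sum of two surface bundles whose fibers are components of $\Sigma_\alpha$, and the two facts are clear.

By (B1), (B2) and the K\"unneth formula, $(\pi_*\B')_\xi$ is the tensor product of the relevant summand of the twisted complex $\CF(X')$ with the Koszul complex of the equations of $T$. So it is quasi-isomorphic to that summand with coefficients in $\F(T)$. Its homology is nonzero by Lemma~\ref{lem:twisted}(3).

\smallskip\noindent\emph{Step 4: Hypothesis \textup{(a)}.}
Suppose that the support of $\B'$ has a point above $\xi$ with $t_z\neq o$, for some $z\notin J$. Let $Y$ be obtained by $\lambda$--surgery on $J\cup\{z\}$, filling the other level curves with large positive coefficients. By (B1), (B2) and Serre vanishing,
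\[ \HF(Y,h,\chi(\Sigma_\alpha);\omega)\neq0 \]
for a character $\omega$ in which $t,s_1,\dots,s_p$ are algebraically independent.

By Step 2, one neighbor $x$ of $z$ in $J\cup\{\alpha,\beta\}$ is not linked to $z$. Sorting gives a surface $\Sigma_{x,z}\subset Y$ that represents $h$ and has Euler characteristic $\chi(\Sigma_\alpha)+2$. By Lemma~\ref{lem:twisted}(1) it has a sphere component. Since both curves miss $F_0$, there are four possibilities.

\emph{The curve $z$ is parallel to $x$.} If $x\in C_j$, then $z\in C_j$. Otherwise ($*$) fails. Either is a contradiction.

\emph{The curve $z$ lies on a torus component of $\Sigma$, or $x\in\{\alpha,\beta\}$ bounds a punctured torus in which $z$ is nonseparating.} The sphere is then homologous to a component $R$ as in ($**$). So $\omega$ takes the value $t^{\eta\cdot R}\neq1$ on it, contrary to Lemma~\ref{lem:twisted}(2).

\emph{The curve $x\in C_j$ bounds a punctured torus in which $z$ is nonseparating.} The sphere meets $x^*$ once, meets $z^*$ algebraically zero times, and misses the other cores. So $\omega$ takes a value $s_j^{\pm1}t^w\neq1$ on it. This again contradicts Lemma~\ref{lem:twisted}(2).

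\emph{The curve $z$ bounds a punctured torus in which $x$ is nonseparating.} By ($*$), $x$ lies in some $C_j$. We may assume that $x=x_j$. Let $x_i,\dots,x_l$ be the longest run of consecutive terms of the chain that contains $x_j$ and consists of nonseparating curves in this punctured torus. If $i>0$, then $x_{i-1}$ meets $x_i$ but does not lie in the punctured torus, so it meets $z$. If $i=0$, then $\alpha$ is linked to $z$ by ($*$). The same holds at the upper end of the run. So we can reroute the chain through $z$, discarding only nonseparating level curves. As $z$ is separating, this contradicts the choice of chain.

Thus (a) holds, and Proposition~\ref{prop:growth} completes the proof.
\end{proof}

\section{Finiteness of L-space knots}\label{sec:proof}

\begin{thmFamily}
Let $S$ be a compact oriented surface with connected boundary, $f$ a mapping class of $S$, and $c_1,\dots,c_m$ simple closed curves in $S$. Only finitely many L-space knots occur as bindings of the open books $(S,\,f\,T_{c_1}^{n_1}\cdots T_{c_m}^{n_m})$.
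\end{thmFamily}

\begin{proof}
Take a counterexample with $m$ minimal. Then $m\ge1$ and every $c_i$ is essential. Choose a sequence of vectors $n$ whose bindings $K_n$ are distinct L-space knots. The sequence is divergent. Otherwise some coordinate would be constant on a subsequence, and we could absorb that twist into $f$, replacing other curves by their images under it.

Place the $c_i$ on distinct pages of each open book. Their exterior in $M_{K_n}$ is independent of $n$, and $M_{K_n}$ is its filling along the slopes $\mu_i+n_i\lambda_i$.

Suppose that $\lambda_i$ and $\lambda_j$, with $i\ne j$, cobound an annulus in $M_{K_n}-\nbhd(c_i\cup c_j)$. Twisting along it shows that $K_n$ also arises from a vector whose $j$th coordinate is $0$. By minimality of $m$, this happens for only finitely many terms. We discard them.

For each $n$, choose a curve $c_i$ that maximizes the invariant $s$ of Section~\ref{sec:pairs} for the knot $K_n$. After passing to a subsequence, it is always the same curve $c$. Proposition~\ref{prop:pair} now gives:
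\begin{itemize}
\item[($\dagger$)] If $e$ is one of the other curves, then every disk bounded by $\lambda_e$ in $M_{K_n}(c)-\nbhd(e)$ has zero intersection with $c^*$.
\end{itemize}

Glue $G$ to $M_{K_n}$, matching meridians and matching longitudes. The result $Y_n$ fibers over the circle with fiber $\Sigma=S\cup F_0$, and $H_2(Y_n)$ is generated by $[\Sigma]$. By Lemma~\ref{lem:Lspace}(2) and the pairing theorem, $\dim\HF(Y_n)$ is bounded.

On the other hand, perform $\lambda_c$--surgery on $c$ and cut at its level. This gives a presentation as in Section~\ref{sec:level}. Here $\alpha=c$, the curve $\beta$ is a fixed image of $c$, and the level curves are the other $c_i$. We have $X(n)=M_{K_n}(c)\cup G$. Put $\eta=[c^*]$.

Hypothesis (i) of Proposition~\ref{prop:level} is Lemma~\ref{lem:Lspace}(1), and (iii) is ($\dagger$). For (ii), a class that has zero intersection with $c^*$ comes from $Y_n-\nbhd(c)$, and so is a multiple of $[\Sigma]=h$. Hence $\B_\eta$ grows. Using $c^*$ as the knot, (B1) gives $H(\B_\eta(n))=\HF(Y_n)$. So these groups have unbounded dimension, a contradiction.
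\end{proof}

\begin{thmVolume}
For any $g$ and $V$, there are only finitely many L-space knots $K$ with $g(K)\le g$ and $\vol(K)\le V$.
\end{thmVolume}

\begin{proof}
Fix a fiber $S$ of positive genus. Let $\varphi$ be the monodromy of a knot with fiber $S$ and volume at most $V$. We show that $\varphi$ is conjugate into one of finitely many families as in Theorem~\ref{thm:family}.

Cut $S$ along the canonical reduction system of $\varphi$, and choose one piece from each $\varphi$--orbit. Its first return map $\psi$ is periodic or pseudo-Anosov. There are finitely many conjugacy classes of periodic maps. In the pseudo-Anosov case, the mapping torus of $\psi$ has volume at most $V$. Brock proved that this volume is comparable to the Weil--Petersson translation distance of $\psi$ \cite{Br2}, and that the Weil--Petersson metric is equivariantly quasi-isometric to the pants graph \cite{Br1}. In both cases, then, $\psi$ moves some pants decomposition a distance bounded in terms of $S$ and $V$.

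Carry these decompositions around the orbits by $\varphi$, and add the reduction system. We get a pants decomposition $P$ of $S$, and a path $P=P_0,\dots,P_\ell=\varphi(P)$ of bounded length in the pants graph.

Choose representatives for the finitely many orbits of pants decompositions of $S$. For a representative $Q$, let $\Gamma_Q$ be the abelian group generated by twists along $Q\cup\partial S$. It has finite index in the stabilizer of $Q$, and it acts with finitely many orbits on the neighbors of $Q$. So we can write $P_i=g_iQ_i$, with $Q_i$ a representative, in such a way that
\[ g_{i+1}=g_i\tau_if_i\quad(i<\ell),\qquad \varphi g_0=g_\ell\tau_\ell f_\ell. \]
Here $\tau_i\in\Gamma_{Q_i}$, and the $f_i$ belong to a fixed finite set. Thus
\[ g_0^{-1}\varphi g_0=\tau_0f_0\cdots\tau_\ell f_\ell. \]
There are finitely many choices for $\ell$, the $Q_i$ and the $f_i$. For each choice, moving the $f_i$ to the left gives a family as in Theorem~\ref{thm:family}.
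\end{proof}

\section{L-space knots in twist families with linking number zero}\label{sec:zero}

We begin as in \cite[Section~3]{BM1}, with results of Gabai, Ni, and Scharlemann and Thompson. The additional step is to exclude a double twist along a curve with page framing $\pm1$.

\begin{thmZero}
Let $\{K_n\}$ be a twist family with $\lk(K,c)=0$. If each of $K_m$ and $K_n$ is tight fibered up to mirroring, then $|m-n|\le1$. In particular, $K_n$ is an L-space knot for at most two integers $n$.
\end{thmZero}

\begin{proof}
Suppose that $|m-n|\ge2$. Let $F$ have least genus among Seifert surfaces for $K$ that are disjoint from $c$. It has minimal genus for all but at most one member of the family \cite[Corollary~2.4]{Ga2}. After reindexing, we may assume that $m=0$, that $F$ is the fiber of $K_0$, and that $|n|\ge2$. Then $c$ lies in the complementary product $F\times[0,1]$.

If $F$ were compressible after $(-\frac1n)$--surgery on $c$, the slope would be integral by \cite[Theorem~0.1]{ST2}. So $F$ stays incompressible. It is therefore the fiber of $K_n$, and the surgery turns the product into a product. By \cite[Theorem~1.1]{NiP}, one of two things happens. Either $c$ has a projection to $F$ with one crossing and the slope is integral, or $c$ is isotopic into $F$ and the slope has distance one from the page framing. Only the second is possible here.

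So $c$ is a curve on $F$. It is essential because it is not split from $K_0$. If $k\in\Z$ is its page framing relative to its Seifert framing, then $|1+nk|=1$. As in Lemma~\ref{lem:Lspace}(1), $k=0$ would make both $K_0$ and its mirror overtwisted. Hence $nk=-2$, and so $k=\pm1$. In particular $c$ is nonseparating in $F$. Rewriting the page slope in terms of the new meridian shows that $c$ has page framing $-k$ on the fiber of $K_n$, where it is again unknotted.

A nonseparating curve on a page can be Legendrian realized with the page framing as its contact framing. So by Bennequin's inequality, a nonseparating unknot on the fiber of a tight fibered knot has negative page framing. Therefore one of $K_0,K_n$ is tight fibered, and the other is the mirror of a tight fibered knot. One monodromy is then right-veering and the other is left-veering \cite{HKM}.

The two monodromies have the form $\varphi$ and $\varphi\,T_c^{\pm2}$, so they agree on every arc disjoint from $c$. Hence $\varphi$ fixes every such arc up to isotopy. It follows that $\varphi_*$ fixes the nonzero class $[c]\in H_1(F)$. This contradicts $\det(1-\varphi_*)=\pm1$.
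\end{proof}

\section{Questions}

By Theorem~\ref{thm:volume}, the following is equivalent to Conjecture~\ref{conj}.

\begin{question}
Is the volume of an L-space knot bounded by a function of its genus?
\end{question}

Our argument needs all the knots to be Dehn fillings of one manifold. For unbounded volume one would need an analogue of Proposition~\ref{prop:level} in which powers of Dehn twists are replaced by complicated mapping classes of larger subsurfaces.

The proof of Theorem~\ref{thm:family} is by contradiction and gives no count. Theorem~\ref{thm:zero} suggests that more is true.

\begin{question}
Is the number of L-space knots in Theorem~\ref{thm:family} bounded in terms of $m$ alone?
\end{question}

Apart from tightness and a bound on rank, we used the L-space hypothesis only through the indecomposability in Lemma~\ref{lem:Lspace}(2).

\begin{question}
Can infinitely many tight fibered knots of bounded volume have the same knot Floer homology?
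\end{question}

\end{document}
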